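\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\se}{\mathsf e}
\newcommand{\sv}{\mathsf v}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Adams--Johnson packets for reductive $p$-adic groups}
\author{Claude}
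\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over a finite extension of $\mathbb Q_p$, with no restriction on $p$. We construct local Arthur packets for the parameters attached to sufficiently regular unitary characters of an elliptic twisted Levi subgroup $L$. The subgroup may be wildly ramified, and the parameters are non-tempered unless $L$ is a torus. We prove that the members of these packets are irreducible and unitary, that the packets are stable, and that they satisfy the endoscopic character identities. Each member is singled out by a formula of Weyl type for its character away from the singular set. This gives a $p$-adic counterpart of the theorem of Adams and Johnson for real groups.
\end{abstract}

\section{Introduction}

In this paper we prove the unitarity, stability and endoscopy statements of Arthur's local conjecture \cite{A89} for a family of non-tempered parameters. The group $G$ is any connected reductive group over any finite extension $F$ of $\mathbb Q_p$.

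We first recall the conjecture. To a parameter $\psi$, with centralizer $S_\psi\subset\widehat G$, it attaches a finite set of irreducible \emph{unitary} representations, paired with $S_\psi$. Let $s_\psi$ be the image of $-1$ in Arthur's $\mathrm{SL}_2$. The sum $\sum\langle s_\psi,\pi\rangle\Theta_\pi$ should be stable. For $s\in S_\psi$, the sum $\sum\langle s_\psi s,\pi\rangle\Theta_\pi$ should be, up to a normalizing constant, the transfer of the corresponding stable sum on an endoscopic group.

Such packets are available for classical groups \cite{A13,Mok,AGIKMS}, and Takanashi \cite{Tak} has recently constructed them for $G_2$. For general $G$ there is a geometric candidate \cite{CFMMX}, whose properties are conjectural. The explicit constructions for general $G$ require tame ramification. In that setting there are Hecke algebra isomorphisms attached to twisted Levi subgroups \cite{AFMO,FK}, and endoscopic identities for regular supercuspidal packets when $p$ is large \cite{FKS}. Ciubotaru \cite{C26} has shown that Aubert duality preserves unitarity when $p$ does not divide the order of the Weyl group. Over $\mathbb R$, in contrast, Adams and Johnson \cite{AJ} treated every group at once, for the parameters that come from regular characters of elliptic twisted Levi subgroups. We do the same over $F$.

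We need some definitions before stating the results. Fix a non-trivial character $\psi_F$ of $F$ and a non-degenerate invariant symmetric form $B$ on $\fg$. Let $L\subset G$ be an \emph{elliptic twisted Levi subgroup}: it is the centralizer of an $F$-torus, and its split center $A_L$ equals $A_G$. Let $\fz$ be the center of $\fl$, let $V=\fl^\perp$, and let $\mathcal R$ be the set of weights of $Z(L)^0$ on $V\otimes\overline F$. Fix unitary $\chi$-data $(\chi_\alpha)_{\alpha\in\mathcal R}$ (see section \ref{notation}). For $X\in\fz$ with all $\alpha(X)\ne0$, and $\gamma\in L$ with $\gamma-1$ invertible on $V$, put
\[
\tau_G(\gamma,X)=\prod_{\alpha\in\mathcal R/\Gamma}\chi_\alpha\Big(\det\Big(\frac{\Ad(\gamma)-1}{\alpha(X)}\ \Big|\ \fg_\alpha\Big)\Big),\qquad \Gamma=\mathrm{Gal}(\overline F/F).
\]

A bounded class $a\in H^1(W_F,Z(\widehat L))$ defines a unitary character $\theta$ of $L$ and of each inner form of $L$. Fix a small lattice $\Lambda_0\subset\fl$. A \emph{differential} of $\theta$ is an $X\in\fz$ such that $\theta(\exp Y)=\psi_F(B(X,Y))$ for $Y\in\Lambda_0$.

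\begin{definition}
The character $\theta$ is \emph{$(\varepsilon,R)$-regular} if it has a differential $X$ with $|X|\ge R$ and $|\alpha(X)|\ge\varepsilon|X|$ for all $\alpha\in\mathcal R$.

A \emph{window} is a set of strongly regular elliptic elements of $G$, invariant under conjugation and under $A_G$, which meets each elliptic maximal torus in an open set that is compact modulo $A_G$.
\end{definition}

As $\varepsilon\to0$, the proportion of a ball in $\fz$ that violates the inequalities $|\alpha(X)|\ge\varepsilon|X|$ tends to zero. Thus the theorems below cover a set of differentials of density one.

Let $\cO\subset\fg$ be the stable class of $X$. The centralizer $L'$ of any $X'\in\cO$ is an inner form of $L$, and it inherits $\chi$-data and a character $\theta'$. For a strongly regular $\gamma$, let $\ft_\gamma$ be the Lie algebra of its centralizer. For $X'\in\ft_\gamma\cap\cO$ put
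\[
w_G(\gamma,X')=|D_{L'}(\gamma)|^{1/2}\,\tau_G(\gamma,X')\,\theta'(\gamma).
\]
We write $\gamma_F$ for the Weil index.

\begin{theorem}\label{main1}
Let $\varepsilon>0$ and let $C$ be a sufficiently large window. There is an $R$ such that for every $(\varepsilon,R)$-regular $\theta$ there is a unique irreducible representation $\pi(L,\theta)$ of $G$ whose Aubert dual is square integrable and whose character satisfies
\begin{equation}\label{weyl}
|D_G(\gamma)|^{1/2}\,\Theta_{\pi(L,\theta)}(\gamma)=\gamma_F(-\tfrac12B|_V)\sum_{X'\in\ft_\gamma\cap\Ad(G)X}w_G(\gamma,X'),\qquad\gamma\in C.
\end{equation}
This representation is unitary. It is tempered if and only if $L/A_G$ is compact.
\end{theorem}

The $\chi$-data give an $L$-embedding $\xi:{}^LL\to{}^LG$ \cite{Kal}. Let $\mathrm{pr}:\mathrm{SL}_2(\C)\to\widehat L$ be the principal homomorphism attached to a $\Gamma$-stable pinning. Our Arthur parameter is trivial on Deligne's $\mathrm{SL}_2$ and is given by
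\[
\psi:W_F\times\mathrm{SL}_2(\C)\to{}^LG,\qquad\psi(w,h)=\xi\big(a(w)\,\mathrm{pr}(h)\rtimes w\big).
\]
The $G$-orbits $\cO_x\subset\cO$ are indexed by $x\in\ker(H^1(F,L)\to H^1(F,G))$. By \cite{Ko86}, this is the group of characters of the finite group $Z(\widehat L)^\Gamma/Z(\widehat G)^\Gamma$. Each orbit gives a pair $(L_x,\theta_x)$, and we put $\pi_x=\pi(L_x,\theta_x)$.

For $s\in Z(\widehat L)^\Gamma$, let $H$ be the elliptic endoscopic group defined by $\widehat H=Z_{\widehat G}(s)^0$ and $\widehat H\,\xi(W_F)$. Fix a bounded $L$-isomorphism $\eta:{}^LH\to\widehat H\,\xi(W_F)$, independently of $a$. As usual, one first replaces $G$ by a $z$-extension if no such $\eta$ exists. We will see that $\psi=\eta\circ\psi_H$, where $\psi_H$ is a parameter of the same kind for $H$.

\begin{theorem}\label{main2}
For every $\varepsilon>0$ there is an $R$ such that the following hold whenever $\theta$ is $(\varepsilon,R)$-regular.

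(a) $S_\psi=Z(\widehat L)^\Gamma$, and the representations $\pi_x$ are pairwise inequivalent.

(b) The distribution $S\Theta_\psi=\sum_xe(L_x)\Theta_{\pi_x}$ is stable. Here $e(L_x)$ is the Kottwitz sign.

(c) For every $s\in S_\psi$ and all matching test functions $f$ and $f^H$,
\[
S\Theta_{\psi_H}(f^H)=c\sum_x\langle s,x\rangle\,e(L_x)\,\Theta_{\pi_x}(f),
\]
where $c$ is the explicit non-zero constant in \eqref{constant}.
\end{theorem}

Since $e(L_x)=e(L)\langle s_\psi,x\rangle$, these are the signs in Arthur's conjecture. For example, let $G$ be the split group $E_8$ over $\mathbb Q_2$. Let $L$ be of type $E_7$, with center the norm one torus of any quadratic extension. We obtain infinitely many packets of two unitary representations, for which Arthur's $\mathrm{SL}_2$ is principal in $E_7$.

We now outline the proof. At the scale $|X|^{-1/2}$ in the directions transverse to $L$, the group $G$ degenerates to the semidirect product of $L$ with a Heisenberg group. This gives an isomorphism of Hecke algebras with no tameness hypothesis. Unitarity follows by showing that the negative part of the invariant Hermitian form, if it were non-zero, would meet a one-dimensional isotypic space. Stability and endoscopy can be read off from \eqref{weyl} on a window. We then show that an identity among these characters which holds on windows holds everywhere.

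Several ideas are borrowed. Normalizing a representation by a Weyl formula whose denominator is built from extensions of class field characters goes back, for $\mathrm{PGL}_2$, to Adrian \cite{Ad}. It was developed in general by Kaletha \cite{Kal}, in whose language the $\chi$-data and $\theta$ together form a genuine character of a double cover of $L$. Fintzen and Kaletha \cite{FK} relate that cover to the Weil representation in the tame case. Hecke algebra isomorphisms of this kind originate with Howe and Moy \cite{HM}. We use Kazhdan's device of finite presentation \cite{KaC} and the positive elements of Bushnell and Kutzko \cite{BK}. Signature characters are due to Vogan \cite{V}, and were used for $p$-adic groups in \cite{BM,C18}. Lemma \ref{descent} adapts a descent argument of Howe \cite{H74}. The uniqueness proof uses the orthogonality argument of Henniart, as in \cite{CO}. The reduction of endoscopic identities to the Lie algebra follows the pattern of \cite{FKS}.

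We also record what is not proved. We give no value for $R$. The pairing with $S_\psi$ is normalized by the base point $X$ and not by a Whittaker datum. We do not compare our packets with those of \cite{A13,Tak} where both exist, and we do not discuss the associated $L$-packet or global multiplicities.

\section{Notation and Definitions}\label{notation}

We use the same letter for an $F$-group and its group of $F$-points, and often write $gY$ for $\Ad(g)Y$. Norms on vector spaces are ultrametric, and lattices are compact open subgroups. The dual of a lattice $\Lambda$ under $\psi_F\circ B$ is $\Lambda^\perp$. Fourier transforms use the kernel $\psi_F(-B(\cdot,\cdot))$. For a symmetric form $Q$, the number $\gamma_F(Q)$ is the Weil index of $v\mapsto\psi_F(Q(v,v))$.

For $\alpha\in\mathcal R$, let $F_\alpha\supset F_{\pm\alpha}$ be the fields of definition of $\alpha$ and of $\{\pm\alpha\}$. Call $\alpha$ \emph{symmetric} if they differ. A set of \emph{$\chi$-data} is a Galois equivariant family of characters $\chi_\alpha$ of $F_\alpha^*$ with $\chi_{-\alpha}=\chi_\alpha^{-1}$, such that for symmetric $\alpha$ the character $\chi_\alpha$ extends the quadratic character $\kappa_\alpha$ of $F_{\pm\alpha}^*$ attached to $F_\alpha$.

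We write $D_G$ for the Weyl discriminant and $r(L)$ for the semisimple $F$-rank. Thus $e(L)=(-1)^{r(L^*)-r(L)}$, where $L^*$ is the quasi-split inner form \cite{Ko83}. Hecke algebras are denoted $\cH(G)$ and $\cH(G,K)$, and $\se_K$ is the normalized Haar measure of a compact group $K$. We identify a group element with its Dirac measure.

Let $\mathbb D=\sum_P(-1)^{\dim A_P/A_G}\,i_P^Gr_P^G$, summed over standard parabolic subgroups. It does not change characters on the elliptic set. We use the following result of Aubert, Bernstein and Schneider--Stuhler; see \cite[Theorem 1.1 and section 3]{BBK}. If $\delta$ is irreducible, then $\mathrm{Ext}_G^d(\delta,\cH(G))$ is non-zero for exactly one $d$. It is the contragredient of an irreducible representation $\pi$, the \emph{Aubert dual} of $\delta$, and
\begin{equation}\label{aubert}
\mathbb D\delta=(-1)^{d-\dim A_G}\pi .
\end{equation}

Transfer factors are those of \cite{LS87}, without the term $\Delta_{IV}$ and with an arbitrary normalizing constant. We use the variant $\Delta'$ of \cite{KS}, so that $\Delta(\gamma_H,\gamma')=\langle s,\mathrm{inv}(\gamma,\gamma')\rangle\Delta(\gamma_H,\gamma)$.

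\section{Adams--Johnson packets for real groups}

We briefly describe the real case for comparison. It is not used in the proofs.

Suppose $G$ is a real group with a compact maximal torus $T$. Let $L\supset T$ be the centralizer of an element of $\ft$, and let $\mathfrak q=\fl_\C\oplus\mathfrak u$ be a parabolic subalgebra. A sufficiently regular unitary character $\lambda$ of $L$ gives, by cohomological induction, an irreducible representation $A_{\mathfrak q}(\lambda)$. It is unitary by \cite{V}. Up to sign, its character on $T$ is a sum of Weyl translates of
\[
\frac{e^{\lambda+\rho(\mathfrak u)}}{\prod_{\beta\in\Delta(\mathfrak u)}(e^{\beta/2}-e^{-\beta/2})},
\]
whose numerator and denominator live on a double cover \cite{AV}. Adams and Johnson let $(L,\lambda)$ run through a stable class, and prove the analogues of theorem \ref{main2}(b) and (c). Formula \eqref{weyl} has the same shape. The absolute value of the denominator is $|D_G/D_L|^{1/2}$, and $\tau_G$ supplies its phase. The next section constructs a substitute for cohomological induction.

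\section{Unitary representations attached to characters of twisted Levi subgroups}

\subsection{Setup}\label{setup}

To prove theorems \ref{main1} and \ref{main2}, it suffices to show that every sequence of $(\varepsilon,R_n)$-regular characters $\theta_n$, with $R_n\to\infty$, has a subsequence along which the conclusions eventually hold. Let $X_n$ be the differentials. After passing to a subsequence there are $t_n\in F^*$ with
\[
t_n\to0,\qquad t_n^2X_n\to X\in\fz,\qquad\alpha(X)\neq0\ \text{ for all }\alpha\in\mathcal R.
\]
From now on $X$ denotes this limit and $\cO$ its stable class. Objects without a subscript $n$ are fixed unless we say otherwise, and assertions are made for $n$ large. For $X'=gX\in\cO$, with $g\in G(\overline F)$, put $X'_n=gX_n$. This does not depend on $g$. Since $t_n^2$ is a square in $F$, we have $\tau_G(\gamma,X_n)=\tau_G(\gamma,X)$. We may therefore prove the theorems with $X$ in place of $X_n$.

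\begin{lemma}\label{slice}
(a) The map $V\times\fl\to\fg$, $(U,Y)\mapsto\Ad(\exp U)Y$, is an analytic isomorphism near $(0,X)$. If $Y\in\fl$ is near $X$ and $N\in V$ is small, then $Y+N=\Ad(\exp U)(Y+Z)$ with $U=O(|N|)$ in $V$ and $Z=O(|N|^2)$ in $\fl$.

(b) Let $X',X''\in\cO$, and let $Y'\in\fl'$ and $Y''\in\fl''$ be sufficiently near $X'$ and $X''$. If $g\in G(\overline F)$ and $gY'=Y''$, then $gX'=X''$.
\end{lemma}

\begin{proof}
Part (a) holds because $\mathrm{ad}X$ is invertible on $V$ and $[V,\fl]\subset V$. For (b), conjugate over $\overline F$ so that $X'=X''=X$ and the semisimple parts of $Y'$ and $Y''$ lie near $X$ in one Cartan subalgebra of $\fl$. They differ by a Weyl element, which moves $X$ very little and hence fixes it. Their centralizers are connected and lie in $L$. So $g\in L(\overline F)$.
\end{proof}

\subsection{The Weil index}

\begin{lemma}\label{index}
(a) Let $S$ be an invertible $B$-self-adjoint operator on $V$ that commutes with $Z(L)^0$. Then
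\[
\gamma_F\big(\tfrac12B(S\,\cdot,\cdot)\big)=\gamma_F(\tfrac12B|_V)\prod_{\alpha\in\mathcal R/\Gamma}\chi_\alpha\big(\det(S|\fg_\alpha)\big).
\]

(b) The number $c_G=e(L)\gamma_F(-\tfrac12B|_V)$ is unchanged if $L$ is replaced by the centralizer $L'$ of another $X'\in\cO$.
\end{lemma}

\begin{proof}
(a) On the summand belonging to an asymmetric pair $\pm\Gamma\alpha$, both forms are hyperbolic and the two factors on the right cancel. On the summand belonging to a symmetric $\alpha$, both forms are traces of Hermitian forms for $F_\alpha/F_{\pm\alpha}$, whose determinants differ by $\det(S|\fg_\alpha)$. In a given rank, the Weil index of such a form is a constant times $\kappa_\alpha$ of its determinant \cite{We}.

(b) The Weil index is multiplicative in orthogonal sums, so it suffices to compare $\fl$ and $\fl'$. Their forms differ by a class in $H^1(F,L_{ad})$, acting through $L_{ad}\to\mathrm{SO}(\fl)$. They have the same discriminant, and the ratio of their Weil indices is the ratio of their Hasse invariants. This is the image of the class in $H^2(F,\mu_2)$ under the connecting map of the spin cover. The spin weights are congruent modulo the root lattice to the half sum of the positive roots. So the image is $e(L)e(L')$, by \cite{Ko83}.
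\end{proof}

The space $V$ has the $L$-invariant symplectic form $\langle v,w\rangle=B(X,[v,w])$. Give $V$ the measure that is self-dual for this form. Let $(\rho,\cS)$ be the smooth unitary Schr\"odinger representation, so that $\rho(v)\rho(w)=\psi_F(\frac12\langle v,w\rangle)\rho(v+w)$. Its matrix coefficients have compact support in $V$.

\begin{proposition}\label{weil}
There is a smooth unitary representation $\omega$ of $L$ on $\cS$, trivial on $Z(G)$, such that $\omega(l)\rho(v)\omega(l)^{-1}=\rho(lv)$ and
\begin{equation}\label{weilchar}
\int_V\rho(w)\omega(l)\rho(-w)\,dw=\frac{\gamma_F(-\frac12B|_V)\,\tau_G(l,X)}{|\det(l-1|V)|^{1/2}}
\end{equation}
whenever the determinant is non-zero.
\end{proposition}

\begin{proof}
Let $L^\circ\subset L$ be the dense open set on which $d(l)=|\det(l-1|V)|$ is non-zero. For $l\in L^\circ$ put $c(l)=(l+1)(l-1)^{-1}$ and
\[
W(l)=d(l)^{1/2}\int_V\rho(lw)\rho(-w)\,dw=d(l)^{-1/2}\int_V\psi_F\big(\tfrac14\langle c(l)v,v\rangle\big)\rho(v)\,dv .
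\]
These are Howe's operators \cite{H73,Th}. From the first expression, $W(l)\rho(v)=\rho(lv)W(l)$ and $W(l)^*=W(l^{-1})$. If $l_1,l_2,l_1l_2\in L^\circ$, then $W(l_1)W(l_2)$ is a multiple of $W(l_1l_2)$. Comparing the coefficients of $\rho(0)$ expresses the multiple as a Gaussian integral. We have
\[
c(l_1)+c(l_2)=2(l_1-1)^{-1}(l_1l_2-1)(l_2-1)^{-1},
\]
so the absolute values cancel and the multiple is $\gamma_F(\frac12B(S\,\cdot,\cdot))$, where
\[
S=\mathrm{ad}(X)\,(l_1-1)^{-1}(l_1l_2-1)(l_2-1)^{-1}.
\]
By lemma \ref{index}(a), the multiple equals
\[
\gamma_F(\tfrac12B|_V)\,\frac{\tau_G(l_1l_2,X)}{\tau_G(l_1,X)\,\tau_G(l_2,X)}.
\]
Hence $\omega(l)=\gamma_F(-\frac12B|_V)\tau_G(l,X)W(l)$ is multiplicative where defined. It extends to a representation of $L$ by \cite[no.~42]{We}.

Each $\omega(l)$ is a unitary operator times a positive scalar $m(l)$. The function $m$ is a character with $m(l)=m(l^{-1})$, so $m=1$. The matrix coefficients are locally constant on $L^\circ$, which with unitarity gives smoothness. Finally, the integral in \eqref{weilchar} is $d(l)^{-1/2}W(l)^*\omega(l)$.
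\end{proof}

\subsection{The degeneration of $G$ along $L$}

Let $\mathcal A=C_c^\infty(V\times L)$, with the product
\[
(\phi\phi')(v'',l'')=\int\phi(v,l)\,\phi'\big(l^{-1}(v''-v),\,l^{-1}l''\big)\,\psi_F\big(\tfrac12\langle v,v''\rangle\big)\,dv\,dl .
\]
By the Weyl transform, $\mathcal A$ is isomorphic as a $*$-algebra to $\cH(L)\otimes\mathrm{End}_f(\cS)$, where $\mathrm{End}_f(\cS)=\cS\otimes\overline{\cS}$. The element $f\otimes E$ is the function $f(l)\tr\big(E\,(\rho(v)\omega(l))^{-1}\big)$.

Normalize the measure on $G$ to be $dv\,dl$ near $L$ in the coordinates $\exp(v)l$. Put $\iota_n(v,l)=\exp(t_nv)\,l$. For $\phi\in\mathcal A$ and $n$ large, define $\Phi_n\phi\in\cH(G)$, supported on $\iota_n(\mathrm{supp}\,\phi)$, by
\[
\Phi_n\phi\big(\iota_n(v,l)\big)=|t_n|^{-\dim V}\,\theta_n(l)^{-1}\,\phi(v,l).
\]

\begin{lemma}\label{contract}
Fix $\phi,\phi'$ and $f\otimes E$ in $\mathcal A$, and let $(v,l)$ range over a fixed compact set. For $n$ large, $\Phi_n(\phi\phi')=\Phi_n\phi*\Phi_n\phi'$, $\Phi_n(\phi^*)=(\Phi_n\phi)^*$, and
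\[
\iota_n(v,l)*\Phi_n(f\otimes E)=\theta_n(l)\,\Phi_n\big((l*f)\otimes\rho(v)\omega(l)E\big).
\]
The analogous formula holds for multiplication on the right.
\end{lemma}

\begin{proof}
For bounded $v,v'\in V$, the Campbell--Hausdorff formula gives
\begin{equation}\label{CH}
\exp(t_nv)\exp(t_nv')=\exp\big(t_n(v+v'+O(t_n))\big)\,\exp\big(\tfrac12t_n^2[v,v']_\fl+O(t_n^3)\big),
\end{equation}
with the two exponents in $V$ and in $\fl$. The last factor tends to $1$, and $\theta_n$ takes on it the value $\psi_F(\frac12\langle v,v'\rangle)$. Our functions are locally constant and compactly supported, so the error terms have no effect for $n$ large. The assertions follow by substitution.
\end{proof}

\subsection{An isomorphism of Hecke algebras}\label{hecke}

Fix a small lattice $\Lambda\subset\fg$ such that $J=\exp(\frac12\Lambda)$ is a uniform pro-$p$ group. Let $A$ be a maximal split torus of $L$ and $M$ its centralizer in $L$. Let $L_0$ be a special maximal compact subgroup, so that $L=L_0ML_0$. For a weight $\lambda$ of $A$ on $\fg$, extend $|\lambda|$ to a positive character of $M$. Each chamber $\mathcal C$ of the arrangement of non-zero weights defines a set of positive weights and a monoid
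\[
M_{\mathcal C}=\{z\in M:\ |\lambda|(z)\le1\text{ for all }\lambda>0\}.
\]
These monoids cover $M$, and each is generated by a compact set. Let $\Omega=\Omega^{-1}\subset L$ be a compact set containing $L_0$ and these generators.

Call a lattice \emph{adapted} if it is the sum of its weight components, and each $z\in M$ maps the $\lambda$-component into itself whenever $|\lambda|(z)\le1$. Since $M/A$ is compact, $V$ has an adapted lattice $\cV$. We choose it so that $\cV_\lambda$ and $\cV_{-\lambda}$ are dual under $\psi_F(\langle\cdot,\cdot\rangle)$ for $\lambda\neq0$. We then make the following choices, in order.

\begin{enumerate}
\item A unit vector $\sv\in\cS$ fixed by $\rho(\cV_\lambda)$ for all $\lambda\ne0$. Let $P$ be the projection onto $\C\sv$, and let $\cS_k$ be the span of $\rho(p^{-k}\cV)\sv$. It is finite-dimensional.
\item An integer $i\ge0$ such that $\psi_F(\frac12\langle\cdot,\cdot\rangle)$ is trivial on $p^i\cV$ and $\rho(p^i\cV)$ fixes $\sv$.
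\item An integer $j'\ge0$, large enough for \eqref{coset} below. It depends only on $X$, $\cV$ and $i$.
\item An integer $j\ge j'$ such that $\omega(\Omega)\cS_{j'}\subset\cS_j$ and the function $v\mapsto(\rho(v)\sv,\sv)$ is supported in $\cV+p^{-j}\cV_0$.
\item A lattice $\Lambda_L\subset\Lambda\cap\Lambda_0$ which is a high power of $p$ times the Moy--Prasad lattice of $\fl$ at the special point. It is adapted and $L_0$-stable. We require that $[\Lambda_L,\Lambda_L]\subset p^2\Lambda_L$, that $[\Lambda_L,p^{-j}\cV]\subset p^2\cV$, and that $K_L=\exp\Lambda_L$ acts trivially on $\cS_j$.
\end{enumerate}

We are free to shrink $K_L$. For $-i\le k\le j$ we have compact open subgroups of $J$, depending on $n$,
\[
K_{(k)}=\exp(\Lambda_L\oplus t_np^{-k}\cV)=\iota_n(p^{-k}\cV\times K_L).
\]
By lemma \ref{contract}, $\se_n=\Phi_n(\se_{K_L}\otimes P)$ is a self-adjoint idempotent.

We use two results of Bernstein \cite{Be}. The algebra $\cH(L,K_L)$ is finite over a finitely generated center, and so it is finitely presented. Every irreducible subquotient of $\cH(L)\se_{K_L}$ has a non-zero $K_L$-fixed vector.

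\begin{proposition}\label{iso}
For $n$ large there is an isomorphism of $*$-algebras
\[
\varphi_n:\cH(L,K_L)\to\se_n\cH(G)\se_n
\]
such that $\varphi_n(f)(1)=|t_n|^{-\dim V}f(1)$ for all $f$. For each fixed $f$ we have $\varphi_n(f)=\Phi_n(f\otimes P)$ for $n$ large.
\end{proposition}

\begin{proof}
Choose a finite presentation with a $*$-stable set of generators, and send each generator $f$ to $\Phi_n(f\otimes P)$. By lemma \ref{contract} the finitely many relations hold for $n$ large. This defines a $*$-homomorphism $\varphi_n$ that satisfies the last assertion. Put $T_l=\se_{K_L}\,l\,\se_{K_L}$.

\emph{Step 1: if $\se_ng\se_n\neq0$, then $g\in K_{(j')}LK_{(j')}$.} Let $\Lambda^\flat=\Lambda_L\oplus t_np^i\cV$. For $Y,Y'\in\Lambda^\flat$ the Campbell--Hausdorff series is congruent to $Y+Y'$ modulo $\frac12[\Lambda^\flat,\Lambda^\flat]$. By choice 2, therefore, $\vartheta_n(\exp Y)=\psi_F(B(X_n,Y))$ is a character of $K_{(-i)}$. Its idempotent is $\Phi_n(\se_{K_L}\otimes P^\flat)$, where $P^\flat$ is the projection onto the vectors fixed by $\rho(p^i\cV)$. This idempotent dominates $\se_n$.

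Multiply $X_n+(\Lambda^\flat)^\perp$ by $t_n^2$ and apply lemma \ref{slice}(a). The $V$-components are $O(t_n)$, with a constant independent of $\Lambda_L$. We obtain
\begin{equation}\label{coset}
X_n+(\Lambda^\flat)^\perp\subset\Ad\big(\exp(t_np^{-j'}\cV)\big)(X_n+\cB)
\end{equation}
for a compact set $\cB\subset\fl$ independent of $n$. If $\se_ng\se_n\ne0$, then $g$ intertwines $\vartheta_n$, so $X_n+(\Lambda^\flat)^\perp$ meets its $g$-conjugate. Now use \eqref{coset} and lemma \ref{slice}(b).

\emph{Step 2: for $z\in M$, the element $\varphi_n(T_z)$ spans $\mathcal E_z=\se_n\C[K_{(j)}zK_{(j)}]\se_n$.} Fix a chamber with $z\in M_{\mathcal C}$. It gives Iwahori factorizations $K_{(k)}=K_{(k)}^+K_{(k)}^0K_{(k)}^-$. Put $K^\pm=K_{(0)}^\pm$, $K^0=K_{(j)}^0$ and $\se^\pm=\se_{K^\pm}$. The group $K^0$ normalizes $K^\pm$, and $z$ normalizes $K^0$. Moreover
\begin{equation}\label{positive}
zK^+z^{-1}\subset K^+,\qquad z^{-1}K^-z\subset K^-,
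\end{equation}
and the same inclusions hold for $K_{(j)}^\pm$. By lemma \ref{contract} and choices 1, 4 and 5, $\se_n$ is bi-invariant under $K^\pm$ and supported on $K^+K^0K^-$. Hence $\se_n=\se^+\se^0\se^-$ for a unique smooth measure $\se^0$ on $K^0$. Squaring shows that $\se^0$ is idempotent.

Let $\mathcal F_z=\se^0\C[K^0z]\se^0$. For $x\in\mathcal F_z$, the inclusions \eqref{positive} give $\se^+x\se^-=\se^+x\se_n=\se_nx\se^-$. Consequently
\begin{equation}\label{mult}
(\se^+x\se^-)(\se^+x'\se^-)=\se^+xx'\se^-\qquad(x\in\mathcal F_z,\ x'\in\mathcal F_{z'},\ z,z'\in M_{\mathcal C}).
\end{equation}

We claim that $\mathcal E_z=\se^+\mathcal F_z\se^-$. The space $\mathcal E_z$ is spanned by the elements $\se_nk^+k^0zk^-\se_n$, with $k^\pm=\iota_n(v^\pm,l^\pm)\in K_{(j)}^\pm$ and $k^0\in K^0$. Let $u$ lie in the negative part of $\cV$. By lemma \ref{contract}, the element $\iota_n(u,1)$ fixes $zk^-\se_n$ when it acts on the left. It multiplies $\se_nk^+k^0$ by $\psi_F(\langle v^+,u\rangle)$ when it acts on the right. So the product vanishes unless $v^+\in\cV$, that is, unless $k^+\in K^+$. In the same way it vanishes unless $k^-\in K^-$. What remains is $\se_nk^0z\se_n=\se^+\se^0k^0z\se^0\se^-$, which proves the claim.

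Since $P$ has rank one, $\mathcal E_1=\C\se_n$. So $\se^0$ is a minimal idempotent of $\cH(K^0)$, and so is $z\se^0z^{-1}$. It follows that $\dim\mathcal F_z\le1$, and that a product of non-zero elements of $\mathcal F_z$ and $\mathcal F_{z'}$ is non-zero.

If $z\in\Omega\cap M_{\mathcal C}$, then
\[
\varphi_n(T_z)=\Phi_n(T_z\otimes P)=\theta_n(z)^{-1}\,\se_n\,z\,\Phi_n\big(\se_{K_L}\otimes\omega(z)^{-1}P\big).
\]
This is a non-zero element of $\mathcal E_z$, because $\omega(z)^{-1}\sv\in\cS_j$. Only finitely many $T_z$ occur here, so one bound on $n$ serves for all of them. These $z$ generate $M_{\mathcal C}$, and $T_{zz'}=T_zT_{z'}$ on $M_{\mathcal C}$. Step 2 now follows from \eqref{mult}.

\emph{Step 3: conclusion.} Let $k\in K_{(j')}$ and $l\in L_0$. Lemma \ref{contract} and choice 4 give $\se_nkl\in\varphi_n(T_l)\C[K_{(j)}]$ and $lk\se_n\in\C[K_{(j)}]\varphi_n(T_l)$. By steps 1 and 2 and the Cartan decomposition, every $\se_ng\se_n$ is therefore a multiple of some $\varphi_n(T_lT_zT_{l'})$. So $\varphi_n$ is surjective.

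The element $\varphi_n(T_{lzl'})$ is supported in $JL_0JzJL_0J$. Hence it vanishes at $1$, as does $T_{lzl'}$, unless $z$ lies in a compact set independent of $n$. For the finitely many remaining double cosets we have $\varphi_n(f)=\Phi_n(f\otimes P)$, and the formula for the value at $1$ is clear. Applying this formula to $f^**f$ shows that $\varphi_n$ is injective.
\end{proof}

The irreducible representations $\sigma$ of $L$ with $\sigma^{K_L}\neq0$ now correspond bijectively to the irreducible representations $\Pi_n(\sigma)$ of $G$ that are not killed by $\se_n$. Put
\[
\pi_n=\Pi_n(\mathbf 1),\qquad\delta_n=\Pi_n(\mathrm{St}_L).
\]
Both have central character $\theta_n|_{Z(G)}$. By \cite{BHK}, a $*$-isomorphism of such Hecke algebras which preserves evaluation at $1$ up to a scalar matches the tempered duals, and matches the Plancherel measures up to a scalar. So $\delta_n$ is square integrable, and $\pi_n$ is tempered exactly when $L/A_G$ is compact.

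When $A_G\ne1$, this argument and the pseudo-coefficients below are to be read as follows. Twisting $\theta_n$ by an unramified unitary character of $G$ twists the whole construction by that character. We may thus assume that $\theta_n$ is trivial on a fixed discrete cocompact subgroup $\Xi\cong\mathbb Z^{\dim A_G}$ of $A_G$. Then $\varphi_n$ commutes with translation by $\Xi$, and we work on $L/\Xi$ and $G/\Xi$.

\subsection{On the types that occur in these representations}

A \emph{system} $W$ is a family of admissible representations $W_K$ of the compact open subgroups $K\subset G$, compatible up to isomorphism with restriction and with conjugation. An admissible representation of $G$ gives a system. We will also need a system that does not visibly come from a representation.

\begin{lemma}\label{descent}
There is a smaller level $K'_L\subset K_L$, with idempotents $\se'_n$, such that the following holds for $n$ large. If $W$ is a non-zero system and every irreducible constituent of $W_J$ occurs in $\cH(G)\se_n$, then $\se'_nW_J\ne0$.
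\end{lemma}

\begin{proof}
We use the orbit method \cite{H77,BS}, in the form that is valid also for $p=2$. The character of an irreducible representation of $J$, pulled back to $\Lambda$ by $\exp$, is a positive multiple of the sum of the characters of $\Lambda$ in one $J$-orbit. So the character of $W_J$ on $\Lambda$ is the Fourier transform of a positive $J$-invariant measure $m$ on $\fg/\Lambda^\perp$. Let $\Sigma\subset\fg$ be its support.

Restricting characters to $\Lambda\cap g\Lambda$, and using the compatibilities of $W$ and positivity, we get
\[
g\Sigma\subset\Sigma+g\Lambda^\perp\qquad(g\in G).
\]
Put $U_n=\Ad(G)(X_n+\cB)$. By Mackey's theorem, each constituent of $W_J$ contains a conjugate ${}^g\vartheta_n$ on $\exp(\Lambda\cap g\Lambda^\flat)$. By \eqref{coset} this gives $\Sigma\subset U_n+\Lambda^\perp$. Therefore $\Sigma'=\Sigma\cap U_n$ is non-empty and $J$-invariant, and it has the following property.

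\smallskip
$(*)$ \emph{For each finite set $Q\subset G$ there is a constant, independent of $n$ and $W$, which bounds the distance from $gN$ to $\Sigma'$ for all $g\in Q$ and $N\in\Sigma'$.}
\smallskip

We also use the following fact, for $G$ and for $L$.

\smallskip
$(**)$ \emph{Given a compact set $\mathcal K\subset\fg$, there is a finite set $Q\subset G$ such that every sufficiently large $N\in\Ad(G)\mathcal K$ satisfies $|gN|\le|N|/2$ for some $g\in Q$.}
\smallskip

Indeed, after rescaling, large elements of $\Ad(G)\mathcal K$ are close to a compact set of non-zero nilpotent elements. Each of those has $0$ in the closure of its orbit.

The sets $t_n^2U_n$ lie in $\Ad(G)\mathcal K$ for a single $\mathcal K$. Applying $(**)$ and $(*)$ repeatedly, we find $N\in\Sigma'$ with $|t_n^2N|$ bounded independently of $n$ and $W$. Any limit point of such elements $t_n^2N$, as $n\to\infty$, is a limit of conjugates of elements tending to $X$. Distinct semisimple orbits have disjoint invariant neighborhoods \cite{HC}. So the semisimple part of the limit point is conjugate to $X$, and $X$ lies in the closure of its orbit. By compactness, for $n$ large an element of a fixed finite subset of $G$ moves $t_n^2N$ into a prescribed neighborhood of $X$.

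Now use $(*)$, lemma \ref{slice}(a) and $J$-invariance. We obtain $X_n+Z\in\Sigma'$ with $Z\in\fl$ and $t_n^2Z$ small. By lemma \ref{slice}(b), $Z\in\Ad(L)\cB$. If $Z$ is large, then $(**)$ gives an $l$ in a fixed finite subset of $L$ with $|lZ|\le|Z|/2$. By $(*)$ and lemma \ref{slice}(a) again, $\Sigma'$ contains $X_n+lZ+Z_1$ with $Z_1\in\fl$ bounded. Repeating this, we reach $X_n+Z\in\Sigma$ with $Z\in\fl$ bounded independently of $n$ and $W$.

Choose $\Lambda'_L$ so small that its dual contains all such $Z$. The multiplicity in $W_J$ of the corresponding character $\vartheta'_n$ is $m\big(X_n+(\Lambda'^\flat)^\perp\big)$, which is positive. So $\Phi_n(\se_{K'_L}\otimes P^\flat)$ does not kill $W_J$. Since $P^\flat$ has finite rank, it is a finite sum $\sum E_kPE'_k$. Lemma \ref{contract} now shows that $\se'_n$ does not kill $W_J$.
\end{proof}

For $n$ large the isomorphism $\varphi'_n$ at level $K'_L$ extends $\varphi_n$, because the two agree on generators. Hence they define the same $\pi_n$. In particular, $\se'_n\pi_n$ is a line.

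\subsection{On the proof that $\pi_n$ is unitary}

\begin{proposition}\label{unitary}
For $n$ large, $\pi_n$ is unitary.
\end{proposition}

\begin{proof}
The character of $\se_n\cH(G)\se_n$ on $\se_n\pi_n$ preserves $*$. So $\pi_n$ is isomorphic to its Hermitian dual, and it carries a non-degenerate invariant Hermitian form. The form is non-zero on the line $\se'_n\pi_n$, since $\se'_n$ is self-adjoint. We take it to be positive there.

For each compact open subgroup $K$, choose a $K$-stable orthogonal decomposition $\pi_n=W_K^+\oplus W_K^-$ into a positive definite and a negative definite part. By Sylvester's law, applied to the multiplicity spaces, the isomorphism class of $W_K^-$ does not depend on the choice. Such decompositions can be restricted and conjugated, so $W^-$ is a system.

The representation $\pi_n$ is a quotient of $\cH(G)\se_n$. If $W^-\neq0$, lemma \ref{descent} gives a non-zero vector in $\se'_nW_J^-$. This is a negative vector on the line $\se'_n\pi_n$, which is impossible.
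\end{proof}

\begin{proposition}\label{dual}
For $n$ large, $\mathbb D\delta_n=(-1)^{r(L)}\pi_n$.
\end{proposition}

\begin{proof}
Let $W$ be an irreducible subquotient of $\cH(G)\se_n$. By lemma \ref{descent}, $\se'_nW$ is non-zero. It is a simple subquotient of
\[
\se'_n\cH(G)\se_n\cong\se_{K'_L}\cH(L)\se_{K_L}.
\]
So it equals $\sigma^{K'_L}$ for an irreducible subquotient $\sigma$ of $\cH(L)\se_{K_L}$. Bernstein's theorem gives $\se_nW=\sigma^{K_L}\ne0$.

It follows that the representations generated by their $\se_n$-vectors are closed under subquotients. So $\delta_n$ has a resolution by sums of copies of $\cH(G)\se_n$, and
\[
\mathrm{Ext}^*_G(\delta_n,\cH(G))\,\se_n\cong\mathrm{Ext}^*_{\cH(L,K_L)}\big(\mathrm{St}_L^{K_L},\cH(L,K_L)\big)\cong\mathrm{Ext}^*_L(\mathrm{St}_L,\cH(L))\,\se_{K_L}.
\]
The right side is the trivial module, placed in degree $r(L)+\dim A_G$. Now apply \eqref{aubert}.
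\end{proof}

\section{Character formulas away from the singular set}

\subsection{On the proof that the character of $\pi_n$ is given by \eqref{weyl}}

Let $f_{EP}$ be Kottwitz's Euler--Poincar\'e function on $L$ \cite{Ko88}. Its regular orbital integrals are $1$ on elliptic elements, when elliptic tori are given volume one, and $0$ on other elements. The function $(-1)^{r(L)}f_{EP}$ is a pseudo-coefficient of $\mathrm{St}_L$. We take $K_L$ small enough that $f_{EP}\in\cH(L,K_L)$, and put
\[
f_n=\varphi_n(f_{EP})=\Phi_n(f_{EP}\otimes P).
\]
By proposition \ref{iso} and the remarks after it, $(-1)^{r(L)}f_n$ is a pseudo-coefficient of $\delta_n$. The orbital integrals of a pseudo-coefficient are the complex conjugates of the character values on the regular elliptic set, and vanish at other regular elements \cite{KaG}. With proposition \ref{dual} this gives
\begin{equation}\label{pseudo}
\overline{O_\gamma(f_n)}=\begin{cases}\Theta_{\pi_n}(\gamma)&\text{if $\gamma$ is elliptic,}\\0&\text{otherwise.}\end{cases}
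\end{equation}

\begin{proposition}\label{far}
For each window $C$ and $n$ large, $\Theta_{\pi_n}$ satisfies \eqref{weyl} on $C$.
\end{proposition}

\begin{proof}
Let $\gamma$ range over a compact set of strongly regular elements of an elliptic torus $T$. The set of $g\in G/T$ with $g\gamma g^{-1}\in L$ is a finite union of closed $L$-orbits. The map $g\mapsto g^{-1}X$ identifies the set of these orbits with $\ft\cap\Ad(G)X$.

The integrand of $O_\gamma(f_n)$ is supported in a fixed compact set, and its support approaches these orbits as $n\to\infty$. Consider one orbit. After conjugating we may assume that it is $L/T$. Since $\gamma-1$ is invertible on $V$, the nearby part of the support consists of points $\exp(t_nw)l$ with $w\in V$ bounded. Put $\gamma'=l\gamma l^{-1}$. By \eqref{CH}, the integrand at such a point is
\[
|t_n|^{-\dim V}\,\theta_n(\gamma)^{-1}f_{EP}(\gamma')\,\overline{\big(\rho(w)\omega(\gamma')\rho(-w)\sv,\sv\big)},
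\]
and the measure is $|t_n|^{\dim V}dw\,dl$. We integrate over $w$ by \eqref{weilchar}, and then over $l$ using $O^L_\gamma(f_{EP})=1$. Since $|D_G(\gamma)|=|D_L(\gamma)|\,|\det(\gamma-1|V)|$, the result follows from \eqref{pseudo}.
\end{proof}

\subsection{On whether two representations can share the formula}\label{unique}

Discrete series characters with a given character on $A_G$ are orthonormal for the inner product
\[
\sum_{T\text{ elliptic}}|W(G,T)|^{-1}\int_{T/A_G}|D_G|\,\Theta\,\overline{\Theta'}.
\]
Let $X'\neq X''$ lie in $\ft\cap\cO$. The character $\theta'_n/\theta''_n$ of $T$ has differential $X'_n-X''_n$, which tends to infinity. It is therefore eventually non-trivial on any fixed open subgroup. The other factors of $w_G$ are locally constant on $C\cap T$ and independent of $n$. So $w_G(\cdot,X')$ and $w_G(\cdot,X'')$ are orthogonal on $C\cap T$ for $n$ large.

By proposition \ref{far}, the part of the squared norm of $\Theta_{\delta_n}$ that comes from $C$ is
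\[
\mathrm{mass}(C)=\sum_{T\subset L\text{ elliptic}}|W(L,T)|^{-1}\int_{(C\cap T)/A_G}|D_L|.
\]
As $C$ grows this tends to the squared norm of $\Theta_{\mathrm{St}_L}$, which is $1$. Take $C$ with $\mathrm{mass}(C)>1/2$.

Suppose that another representation satisfies \eqref{weyl} and has a square integrable Aubert dual $\delta'$. Then $\Theta_{\delta'}=\pm\Theta_{\delta_n}$ on $C$. By the Cauchy--Schwarz inequality on the complement of $C$, the inner product of these two characters has absolute value at least $2\,\mathrm{mass}(C)-1>0$. Hence $\delta'\cong\delta_n$. With propositions \ref{unitary}, \ref{dual} and \ref{far}, this proves theorem \ref{main1}.

The same computation shows that the characters of $\pi_x$ and $\pi_{x'}$ are orthogonal on $C$ when $x\ne x'$. So these representations are inequivalent.

\section{Stability and endoscopic character identities}

\subsection{Parameters and transfer factors}

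Let $T\subset L$ be a maximal torus. For a root $\beta$ of $T$ that restricts to $\alpha\in\mathcal R$, put $\chi_\beta=\chi_\alpha\circ N_{F_\beta/F_\alpha}$. Choose any $\chi$-data for the roots of $L$. Together these are $\chi$-data for $(G,T)$, and
\begin{equation}\label{tauroots}
\tau_G(\gamma,X)=\prod_\beta\chi_\beta\Big(\frac{\beta(\gamma)-1}{\beta(X)}\Big),\qquad\gamma\in T,
\end{equation}
where $\beta$ runs over the $\Gamma$-orbits of roots outside $L$.

Let $\xi_{T,L}$ and $\xi_{T,G}$ be the resulting embeddings of ${}^LT$ from \cite[2.6]{LS87}. The property of $\xi$ that we use is that $\xi\circ\xi_{T,L}$ is conjugate to $\xi_{T,G}$ for every $T$ \cite[sections 5 and 6]{Kal}. (Such a $\xi$ exists for any $\chi$-data inflated from the orbits of the Weyl group of $L$. Two such choices change the embeddings $\xi_{T,G}$ by a single character of $L/L_{der}$.)

\begin{lemma}
For $n$ large, $S_{\psi_n}=Z(\widehat L)^\Gamma$.
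\end{lemma}

\begin{proof}
Let $E/F$ be a finite Galois extension that splits $T$. The restriction of $\psi_n$ to $W_E$ is given by a homomorphism into $Z(\widehat L)\subset\widehat T$. It is the parameter of a character $\nu_n$ of $T(E)$, which equals $\theta_n\circ N_{E/F}$ times a fixed character. Its differential is $X_n$. So for $n$ large, $\nu_n$ is non-trivial on every coroot outside $L$ and is moved by every Weyl element outside $L$. The centralizer of $\psi_n(W_E)$ is therefore $\widehat L$. Within $\widehat L$, the centralizer of the principal $\mathrm{SL}_2$ is $Z(\widehat L)$, and $\psi_n(W_F)$ acts on it through $\Gamma$.
\end{proof}

With section \ref{unique}, this proves theorem \ref{main2}(a).

Now fix $s$, $H$ and $\eta$. Only finitely many $s$ modulo $Z(\widehat G)^\Gamma$ have to be considered. Since $\widehat L\subset\widehat H$ and $\xi({}^LL)\subset\eta({}^LH)$, an elliptic maximal torus of $L$ embeds admissibly in $H$. Let $X_H$ be the image of $X$, and let $\cO_H$ be its stable class. The centralizer $L_H$ of $X_H$ is an elliptic twisted Levi subgroup of $H$ and an inner form of $L$. We use on $\fh$ the invariant form that agrees with $B$ on Cartan subalgebras, and we use the same characters $\chi_\alpha$.

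The embeddings $\eta\circ\xi_H$ and $\xi$ agree on $\widehat L$. So $\eta\circ\xi_H=b\cdot\xi$ for a fixed class $b\in H^1(W_F,Z(\widehat L))$. Let $\mu$ be the corresponding unitary character. Then $\psi_n=\eta\circ\psi_{H,n}$, where $\psi_{H,n}$ is attached to the character $\theta_n\mu^{-1}$ of $L_H$. After $\Lambda_0$ is shrunk, this character again has differential $X_n$. Thus all that precedes applies to $H$.

Every root that vanishes on $X$ is a root of $H$. By \cite[2.4]{LS90}, the transfer factor for Lie algebras is constant on the matching regular pairs near $(X_H,X')$, for each $X'\in\cO$. Denote its value there by $\Delta(X_H,X')$. An elliptic torus of $L$ transfers to every $L_x$, and so
\begin{equation}\label{kappa}
\Delta(X_H,X')=\langle s,x\rangle\,\Delta(X_H,X),\qquad X'\in\cO_x .
\end{equation}

\begin{lemma}\label{factor}
Let $X'\in\cO$, let $\gamma\in L'$ be elliptic and strongly regular in $G$, and let $\gamma_H\in L_H$ correspond to $\gamma$ under the inner twist. Then
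\[
\Delta(\gamma_H,\gamma)\,w_H(\gamma_H,X_H)=\Delta(X_H,X')\,w_G(\gamma,X').
\]
\end{lemma}

\begin{proof}
Compute $\Delta$ with the $\chi$-data above, and with the $a$-data $a_\beta=\beta(X')$ for roots outside $L'$. By \eqref{tauroots}, $\Delta_{II}=\tau_G(\gamma,X')/\tau_H(\gamma_H,X_H)$. Since $\eta\circ\xi_{T,H}=b\cdot\xi_{T,G}$, we have $\Delta_{III_2}=\mu(\gamma)$.

The remaining terms depend only on the admissible isomorphism between the two tori. They are the same in the Lie algebra factor at $(X_H+Z,X'+Z)$, for $Z\in\ft_\gamma$ small and regular. At that pair the term $\Delta_{II}$ is $1$, by our choice of $a$-data. So the product of the remaining terms is $\Delta(X_H,X')$.
\end{proof}

Write $\Theta^\natural=|D|^{1/2}\Theta$ for a normalized character restricted to the elliptic set. By proposition \ref{far} and lemma \ref{index}(b), on any window and for $n$ large,
\begin{equation}\label{farstable}
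e(L_x)\Theta^\natural_{\pi_x}(\gamma)=c_G\sum_{X'\in\ft_\gamma\cap\cO_x}w_G(\gamma,X'),\qquad S\Theta^\natural_\psi(\gamma)=c_G\sum_{X'\in\ft_\gamma\cap\cO}w_G(\gamma,X').
\end{equation}
Here and below we drop $n$ from $\psi$ and $\pi_x$. The second expression depends only on the stable class of $\gamma$.

Next apply \eqref{farstable} to $H$. Consider the pairs $(\gamma_H,X'_H)$, up to stable conjugacy, in which $\gamma_H$ matches $\gamma$ and $X'_H\in\ft_{\gamma_H}\cap\cO_H$. The admissible isomorphism sending $\gamma_H$ to $\gamma$ maps such a pair to an element $X'\in\ft_\gamma\cap\cO$. This map is surjective because elliptic tori of $L'$ transfer to $L_H$. It is injective because the stabilizer of $X$ in the Weyl group of $G$ lies in the Weyl group of $H$. Lemma \ref{factor} and \eqref{kappa} now give, on any window and for $n$ large,
\begin{equation}\label{farendo}
\sum_{\gamma_H/\mathrm{st}}\Delta(\gamma_H,\gamma)\,S\Theta^\natural_{\psi_H}(\gamma_H)=c\sum_x\langle s,x\rangle e(L_x)\Theta^\natural_{\pi_x}(\gamma),
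\end{equation}
where
\begin{equation}\label{constant}
c=\Delta(X_H,X)\,c_H/c_G .
\end{equation}

In these identities the bound on $n$ depends on the window. The rest of the paper removes this dependence.

\subsection{Waves on a Lie algebra}

For a reductive Lie algebra $\fm$, let $I(\fm)$ be the space of normalized regular orbital integrals $[\phi]$ of test functions $\phi$. The Fourier transform acts on $I(\fm)$ \cite{HC}. It preserves the subspace $I_{cusp}(\fm)$ of elements supported on the elliptic set \cite{W14}.

Let $\fm$ be the centralizer in $\fg$ of a semisimple element of $G$. Conjugacy in $\fm$ refers to the connected centralizer. Let $X'\in\cO\cap\fm$, and write $\fm=\fm'\oplus V'$, where $\fm'$ is the centralizer of $X'$ and $V'$ is its orthogonal complement. For $u\in I(\fm')$ and $n$ large, define $\lambda_{X',n}u$ by
\[
\widehat{\lambda_{X',n}u}\,(X'_n+Z)=\widehat u(Z),\qquad Z\in\mathrm{supp}\,\widehat u,
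\]
and by requiring that this transform vanish on all other conjugacy classes. This is unambiguous by lemma \ref{slice}(b). The next lemma shows that it defines an element of $I(\fm)$.

\begin{lemma}\label{model}
Let $\phi\in C_c^\infty(\fm'\times V')$, and put $\phi_n(Y+t_ny)=\psi_F(B(X'_n,Y))\,\phi(Y,y)$. There are a fixed $u\in I(\fm')$ and scalars $c_n\ne0$ such that $[\phi_n]=c_n\lambda_{X',n}u$ for $n$ large. If $\phi$ is the product of $\phi'\in C_c^\infty(\fm')$ with the characteristic function of a sufficiently large lattice in $V'$, one can take $u=[\phi']$.
\end{lemma}

\begin{proof}
Up to a scalar, $\widehat{\phi_n}(X'_n+Z+t_n^{-1}N)=\widehat\phi(Z,N)$. For bounded $U\in V'$ and $Z\in\fm'$,
\[
\Ad(\exp t_nU)(X'_n+Z)=X'_n+\big(Z+\tfrac12[U,[U,X']]_{\fm'}+o(1)\big)+t_n^{-1}\big([U,X']+o(1)\big).
\]
By lemma \ref{slice}, applied in $\fm$, these points cover the support of $\widehat{\phi_n}$, and orbital integrals may be computed by first integrating over $U$. So the first assertion holds, with $\widehat u$ the class of
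\[
Z\mapsto\int_{V'}\widehat\phi\big(Z+\tfrac12[U,[U,X']]_{\fm'},\,[U,X']\big)\,dU .
\]
In the second case $U$ is confined to a small lattice, and this function is a positive multiple of $\widehat{\phi'}$.
\end{proof}

\begin{definition}
A \emph{wave} on $\fm$ is a sequence given, for $n$ large, by a finite sum $h_n=\sum_k\lambda_{X^k,n}u_{k,n}$. Here the $X^k\in\cO\cap\fm$ are pairwise non-conjugate, and each $u_{k,n}$ lies in a finite-dimensional space $E_k$ independent of $n$. The wave is \emph{cuspidal} if the $X^k$ are elliptic and the $E_k$ consist of cuspidal elements.
\end{definition}

Waves are closed under sums and under multiplication by arbitrary sequences of scalars.

\begin{lemma}\label{local}
Let $h_n$ be a wave as above.

(a) If $\mathcal U\subset\fm$ is invariant, open and closed, then $1_{\mathcal U}h_n=\sum_k\lambda_{X^k,n}(1_{\mathcal U}u_{k,n})$ for $n$ large.

(b) Let $\mathcal U'$ be an invariant open set of regular semisimple elements. Suppose that on each compact subset of $\mathcal U'$ the function $h_n$ vanishes for $n$ large. Then, for $n$ large, every $u_{k,n}$ vanishes at all points of $\mathcal U'$ in its domain.
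\end{lemma}

\begin{proof}
(a) Let $[\phi']$ run over a basis of $E_k$, and write $\phi'=1_{\mathcal U}\phi'+(1-1_{\mathcal U})\phi'$. By lemma \ref{model}, the image of each piece under $\lambda_{X^k,n}$ is represented by a function supported within $O(t_n)$ of the support of that piece. For $n$ large these supports lie in $\mathcal U$ and in its complement, respectively.

(b) The set $\mathcal U'$ is an increasing union of invariant open and closed sets, each of which consists of the conjugates of a compact subset of $\mathcal U'$. Since the $E_k$ are finite-dimensional, one of these sets $\mathcal U$ has the property that an element of $E_k$ vanishing on $\mathcal U$ vanishes on $\mathcal U'$. By (a), $\sum_k\lambda_{X^k,n}(1_{\mathcal U}u_{k,n})=0$ for $n$ large. The Fourier transforms of the terms have disjoint supports, by lemma \ref{slice}(b). Hence each $1_{\mathcal U}u_{k,n}$ is zero.
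\end{proof}

Let $\mathfrak n$ be an inner form of an elliptic endoscopic Lie algebra of $\fm$. For a class function $u$ on the regular elliptic set of $\mathfrak n$, put
\begin{equation}\label{T}
\cT u(Y)=|H^1(F,T_Y)|^{-1}\sum_{Y_H}\Delta(Y_H,Y)\,u(Y_H).
\end{equation}
The sum is over \emph{rational} conjugacy classes, and $T_Y$ is the centralizer of $Y$. We use the same formula on groups.

We need two theorems of Waldspurger and Arthur, which are unconditional by \cite{Ngo}; see \cite{W97}, \cite[Lemma 3.4]{A96} and \cite[4.10]{W14}. First, endoscopic transfer commutes with the Fourier transform up to a non-zero constant. Second, it identifies $I_{cusp}(\fm)$ with the direct sum, over the elliptic endoscopic data, of the spaces of stable cuspidal orbital integrals that are invariant under the automorphisms of the datum. By Fourier inversion on a stable class, the inverse of this isomorphism is given by \eqref{T}, up to complex conjugation and a constant. It follows that
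\begin{equation}\label{Tfact}
\cT I_{cusp}(\mathfrak n)\subset I_{cusp}(\fm),\qquad\widehat{\cT u}=\mathrm{const}\cdot\cT\widehat u .
\end{equation}

\subsection{Waves on the group}

\begin{definition}
A sequence $h_n$ of class functions on the strongly regular elliptic set of $G$, extended by zero, is a \emph{wave} if it has the following property. For every element $g$ of an elliptic maximal torus, there is an invariant neighborhood of $0$ in $\fg_g$ on which $Y\mapsto h_n(g\exp Y)$ agrees with a cuspidal wave for $n$ large. Waves on $H$ are defined in the same way, using $\cO_H$.
\end{definition}

\begin{proposition}\label{iswave}
The sequence $\Theta^\natural_{\pi_n}$ is a wave.
\end{proposition}

\begin{proof}
By \eqref{pseudo}, we must study the orbital integrals of $\Phi_n\phi$ near $g$, for a fixed $\phi\in\mathcal A$. Decompose $\phi$ by a fixed partition of unity in the variable $l$. If the semisimple part of $l$ is not conjugate to $g$, a small piece around $l$ does not contribute near $g$. The map $\Phi_n$ commutes with conjugation by $L$, so each remaining piece can be moved as close as we like to a semisimple element of $L$ conjugate to $g$. After conjugating $(L,X)$, we may thus assume that $g\in L$ and that $\phi$ is supported where $l$ is near $g$.

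Use the chart
\[
\kappa(U,Y)=\exp(U)\,g\exp(Y)\exp(-U),\qquad U\in(1-g)\fg,\quad Y\in\fg_g .
\]
We apply Harish-Chandra's descent. Up to a constant, the normalized orbital integrals of $\Phi_n\phi$ near $g$ are those of the function $Y\mapsto\int\Phi_n\phi(\kappa(U,Y))\,dU$ on $\fg_g$, summed over the finite group $Z_G(g)/Z_G(g)^0$.

Write $U=U_\fl+t_nu$ and $Y=Y_\fl+t_ny$, with $u,y\in V$. The chart takes the subspace $u=y=0$ onto a neighborhood of $g$ in $L$. So $u$ and $y$ are bounded on the support. Along that subspace, the differential of $\kappa$ takes the $V$-directions to $V$. Taylor's formula therefore gives
\[
\kappa(U,Y)=\exp\big(t_nv+O(t_n^2)\big)\exp\big(t_n^2q+O(t_n^3)\big)\,\kappa(U_\fl,Y_\fl).
\]
Here $v\in V$ is linear in $(u,y)$ and $q\in\fl$ is quadratic in $(u,y)$. Both are analytic in $(U_\fl,Y_\fl)$ and independent of $n$. For $n$ large, $\Phi_n\phi(\kappa(U,Y))$ is thus a scalar times
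\[
\psi_F(-B(X_n,Y_\fl))\cdot\psi_F(-B(X,q))\,\phi\big(v,\kappa(U_\fl,Y_\fl)\big).
\]
Integrate over $U_\fl$ and $u$ and take complex conjugates. The result is a scalar times a function of the form considered in lemma \ref{model}.

So $\Theta^\natural_{\pi_n}(g\exp Y)$ agrees with a wave on an invariant open and closed neighborhood $\mathcal U$ of $0$. By \eqref{pseudo} this wave vanishes on the non-elliptic regular elements of $\mathcal U$. Lemma \ref{local} shows that its product with $1_{\mathcal U}$ is a cuspidal wave.
\end{proof}

\begin{proposition}\label{Twave}
The operator $\cT$ takes waves on $H$ to waves on $G$.
\end{proposition}

\begin{proof}
Let $h_n$ be a wave on $H$, and fix $g$. For $Y\in\fg_g$ small and elliptic, each element that matches $g\exp Y$ is conjugate to some $g_H\exp Y_H$ with $Y_H$ small. Here $g_H$ runs over the finitely many rational classes that match $g$. The admissible embeddings taking $g_H$ to $g$ fall into finitely many classes. Each class makes $\fh_{g_H}$ an inner form of an elliptic endoscopic Lie algebra of $\fg_g$.

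By the descent theorem \cite[Theorem 1.6.A]{LS90}, near $0$ the factor $\Delta(g_H\exp Y_H,g\exp Y)$ is a constant times the transfer factor of this pair of Lie algebras. The weight in \eqref{T} depends only on the torus. So near $0$, $\cT h_n(g\exp Y)$ is a fixed linear combination of functions $\cT h'_n(Y)$, where the $h'_n$ are cuspidal waves on the algebras $\fh_{g_H}$.

It remains to treat $h'_n=\lambda_{X'_H,n}u$, with $X'_H\in\cO_H\cap\fh_{g_H}$. By \eqref{Tfact} we may apply $\cT$ to the Fourier transform. The result is supported on the classes of elements $X'_n+Z$ with $Z$ bounded. Here $X'$ runs over the finitely many classes in $\fg_g$ that match $X'_H$, and these lie in $\cO$.

Every root that vanishes on $X'$ is a root of $H$. So the centralizers of $X'$ in $\fg_g$ and of $X'_H$ in $\fh_{g_H}$ are inner forms of each other. By lemma \ref{slice}(b), $X'_{H,n}+Z_H$ matches $X'_n+Z$ exactly when $Z_H$ and $Z$ correspond under this inner twist. The transfer factor is invariant under multiplication by the square $t_n^2$, and it is constant near $(X'_H,X')$ by \cite[2.4]{LS90}. Therefore
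\[
\cT\widehat{h'_n}(X'_n+Z)=\mathrm{const}\cdot\cT\widehat u(Z),
\]
where the operator on the right belongs to the two centralizers. By \eqref{Tfact}, $\cT\widehat u$ is the Fourier transform of a fixed cuspidal element. Hence $\cT h'_n$ is a cuspidal wave.
\end{proof}

\begin{proposition}\label{rigid}
Let $h_n$ be a wave on $G$, each term of which transforms under $A_G$ by a character. Suppose that on each window $h_n$ vanishes for $n$ large. Then $h_n=0$ for $n$ large.
\end{proposition}

\begin{proof}
Fix $g$ in an elliptic maximal torus, and take a small invariant open and closed neighborhood $\mathcal U$ of $0$ in $\fg_g$. Apply lemma \ref{local}(b) to the set $\mathcal U'$ of $Y\in\mathcal U$ for which $g\exp Y$ is strongly regular. This set is dense in the intersection of $\mathcal U$ with each Cartan subalgebra. So $1_{\mathcal U}u_{k,n}=0$ for all $k$ and $n$ large. By lemma \ref{local}(a), $h_n$ vanishes on $g\exp\mathcal U$ for $n$ large.

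There are finitely many classes of elliptic tori, and each is compact modulo $A_G$. So finitely many of these neighborhoods cover the elliptic set, up to conjugation and $A_G$.
\end{proof}

\subsection{On the proof that the identities hold everywhere}

We now prove theorem \ref{main2}(b) and (c). For an elliptic maximal torus $T$ of $H$, the stable class of a strongly regular element of $T$ contains $|H^1(F,T)|/|H^1(F,H)|$ rational classes \cite{Ko86}. So on stable functions, $|H^1(F,H)|\,\cT$ is the usual transfer of normalized characters.

Suppose first that $G$ is quasi-split, and take $H=G$. Then $|H^1(F,G)|\,\cT$ is the average over stable classes. By propositions \ref{iswave} and \ref{Twave},
\[
S\Theta^\natural_\psi-|H^1(F,G)|\,\cT S\Theta^\natural_\psi
\]
is a wave. By \eqref{farstable}, it vanishes on each window for $n$ large. By proposition \ref{rigid}, $S\Theta_\psi$ is stable on the whole elliptic set for $n$ large.

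Return to general $G$ and $s$. The previous paragraph applies to $H$, so the left side of \eqref{farendo} is $|H^1(F,H)|\,\cT S\Theta^\natural_{\psi_H}$. Both sides of \eqref{farendo} are therefore waves. Both transform under $A_G$ by $\theta_n$, since $\Delta(z\gamma_H,z\gamma)=\mu(z)\Delta(\gamma_H,\gamma)$ for $z\in A_G$. By proposition \ref{rigid}, \eqref{farendo} holds on the whole elliptic set for $n$ large.

Two more results take us beyond the elliptic set. Both are unconditional by \cite{W97,Ngo}.

\begin{enumerate}
\item (Arthur \cite[Theorems 6.1 and 6.2]{A96}.) A linear combination of discrete series characters of a quasi-split group is stable if it is stable on the elliptic set. The transfer of such a combination from an elliptic endoscopic group is a combination of elliptic tempered characters, and so it is determined by its values on the elliptic set.
\item (Hiraga \cite{Hi}.) The operator $\mathbb D$ preserves stable virtual characters. With our normalization of its sign, it commutes with transfer from elliptic endoscopic groups.
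\end{enumerate}

Let $\delta_x$ be the Aubert dual of $\pi_x$. By proposition \ref{dual},
\[
\mathbb D\big((-1)^{r(L^*)}\delta_x\big)=e(L_x)\pi_x .
\]
The same holds on $H$, with the same $L^*$. Since $\mathbb D$ does not change elliptic characters, the identities just proved hold on the elliptic set with $\delta_x$ in place of $e(L_x)\pi_x$, and likewise on $H$. By Arthur's theorem, these identities among discrete series hold as identities of distributions. Applying $\mathbb D$ and Hiraga's theorem gives (b) for quasi-split groups, and (c) in general. For arbitrary $G$, the case $s=1$ of (c) shows that $S\Theta_\psi$ is a multiple of a transfer from the quasi-split inner form, so it is stable. By the reduction in section \ref{setup}, theorem \ref{main2} is proved. \qed

\end{document}
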